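\documentclass[11pt,reqno]{article}
\usepackage{fullpage,enumerate,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumptions}
\newtheorem{problem}[thm]{Open Problem}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\R{\mathbb R}\def\C{\mathbb C}\def\D{\mathbb D}
\def\B{\mathbb B}\def\Z{\mathbb Z}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\eps{\varepsilon}\def\ph{\varphi}\def\sm{\mathsf m}\def\sv{\mathsf v}
\def\gff{h_{\mathrm{GFF}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title{Characterising the Gaussian free field without moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
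\maketitle

\begin{abstract}
We show that a conformally invariant planar field with the domain Markov property is the sum of a multiple of the Gaussian free field, an independent multiple of Cauchy white noise, and a constant. No moment, continuity or boundary assumption is made. With zero boundary conditions only the free field remains, which answers a question of Berestycki, Powell and Ray. We also remove all moments from the characterisation by scaling in dimensions $d\ge2$, and prove that for fields more regular than white noise the Markov property suffices without any symmetry.
\end{abstract}

\section{Introduction}

\subsection{Setup and main result}

The \textbf{Gaussian free field} (GFF) plays for random surfaces the role that Brownian motion plays for random paths, and one would like to recognise it from its structural properties alone. The first theorem of this kind is due to Berestycki, Powell and Ray \cite[Theorem 1.6]{BPR1}. It states that a planar field with conformal invariance, a domain Markov property and zero boundary conditions is a multiple of the GFF, provided it is centred, stochastically continuous and has fourth moments. They asked whether any moment is needed \cite[Open Problem 6.1]{BPR1}. In \cite{BPR2} they lowered the exponent to $1+\eps$, under a stronger boundary condition, and asked about smaller exponents. Aru and Powell \cite{AP} treated all dimensions, with scaling in place of conformal invariance, and Aru and Woessner \cite{AW} replaced independence by martingale conditions. Both of these works assume fourth moments.

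Here we remove the moment and continuity assumptions, and also determine what happens without the boundary condition.

For $U\subset\R^d$ open, write $\cD(U)=C_c^\infty(U)$ and $(f,g)=\int fg$. As in \cite{BPR1}, a \textbf{field} on $U$ is a real stochastic process $((h,f))_{f\in\cD(U)}$ such that each linear relation between test functions is respected almost surely. No continuity in $f$ is required. The unit ball is $\B$, or $\D$ in the plane, and ``near $K$'' means ``on a neighbourhood of $K$''.

\begin{defn}
Let $V\Subset U$ be open. A \textbf{Markov decomposition} of $h$ in $V$ is a representation $h=k+\ph$ by independent fields on $U$ such that $(\ph,\Delta u)=0$ a.s.\ for each $u\in\cD(V)$, and $(k,f)=0$ a.s.\ for each $f$ vanishing near $\overline V$.
\end{defn}

\begin{assumption}\label{ass:conf}
A field $h^D$ is given on each proper simply connected domain $D\subset\C$, and the following hold.
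\begin{enumerate}[(i)]
\item \textbf{(Conformal invariance.)} If $F:D\to D'$ is a conformal bijection, then the process $((h^D,|F'|^2f\circ F))_{f\in\cD(D')}$ has the law of $h^{D'}$.
\item \textbf{(Domain Markov property.)} In each Jordan domain $D'\Subset D$, the field $h^D$ has a Markov decomposition $k+\ph$ in which the restriction of $k$ to $\cD(D')$ has the law of $h^{D'}$.
\end{enumerate}
\end{assumption}

These follow from items (iii) and (iv) of \cite[Assumptions 1.1]{BPR1}. We say that a field $h$ on $\B$ has \textbf{zero boundary conditions} if $(h,\psi_n)\to0$ in probability whenever the $\psi_n\in\cD(\B)$ are nonnegative and radial, have bounded integrals, and have supports which eventually avoid each compact subset of $\B$. This is implied by the hypotheses of each of \cite{BPR1,BPR2,AP}.

Let $G^D$ be the inverse of $-\Delta$ in $D$ with Dirichlet boundary conditions. The GFF $\gff^D$ and \textbf{Cauchy white noise} $\mathcal C$ are the fields with
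\[
\E e^{i(\gff^D,f)}=e^{-\frac12(f,G^Df)},\qquad \E e^{i(\mathcal C,f)}=e^{-\int|f|}.
\]

\begin{thm}\label{thm:conf}
A family $(h^D)$ satisfies Assumptions \ref{ass:conf} if and only if there are $\sigma,\tau\ge0$ and $c_0\in\R$ such that, for every $D$,
\[
h^D=\sigma\gff^D+\tau\mathcal C+c_0\quad\text{in law},
\]
where $\gff^D$ and $\mathcal C$ are independent.
\end{thm}

\begin{corollary}\label{cor:main}
Under Assumptions \ref{ass:conf}, either of the following conditions implies that $h^D=\sigma\gff^D$ in law for every $D$:
\begin{enumerate}[(a)]
\item $h^\D$ has zero boundary conditions;
\item for one $f$ with $\int f\ne0$, the variable $(h^\D,f)$ is integrable and centred.
\end{enumerate}
\end{corollary}

Indeed, $(\tau\mathcal C+c_0,f)$ has the same law for all $f\ge0$ of integral one, and is not integrable if $\tau>0$ and $f\neq0$. Part (a) says that assumption (i) of \cite{BPR1} can be deleted altogether, which settles the questions above. Part (b) says that a first moment can replace the boundary condition. No smaller moment can, as $\mathcal C$ shows.

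\subsection{Higher dimensions, and fields without symmetry}

Set $\gamma=1+d/2$ and $f^{x,r}=r^{-\gamma}f((\cdot-x)/r)$. A field $h$ on $\B$ is \textbf{Markov with scaling} if, in each ball $B(x,r)\Subset\B$, it has a Markov decomposition $k+\ph$ such that $((k,f^{x,r}))_{f\in\cD(\B)}$ has the law of $h$. This is a weak form of the property used in \cite{AP}.

\begin{thm}\label{thm:scal}
Let $d\ge2$, and let $h$ be Markov with scaling and have zero boundary conditions. Then $h=\sigma\gff^\B+\ell$ in law, for some $\sigma\ge0$ and a deterministic linear functional $\ell$. If $f\mapsto(h,f)$ is continuous in probability, then $\ell$ is a harmonic function vanishing at $0$.
\end{thm}

This contains the main theorem of \cite{AP}, where $h$ is assumed to be centred. Our last result uses no invariance and no boundary condition.

\begin{thm}\label{thm:free}
Let $D\subset\R^d$, $d\ge1$, be a bounded domain. Let $h$ be a random distribution which lies a.s.\ in $H^{-d/2}_{\rm loc}(D)$ and has a Markov decomposition in each ball $B\Subset D$. Then $h=\sigma\gff^D+H+m$ in law, where $\sigma\ge0$, $H$ is a random harmonic function independent of $\gff^D$, and $m$ is a deterministic distribution.
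\end{thm}

\subsection{Role of the assumptions}\label{sec:role}

For $0<p\le2$, let $W_p$ be the white noise with $\E e^{i(W_p,f)}=\exp(-\int|f|^p)$. It has the Markov decomposition $W_p1_V+W_p1_{V^c}$ in every $V$. Put
\[
\theta=d/\gamma=2d/(d+2).
\]
\begin{itemize}
\item $W_\theta$ is Markov with scaling, so Theorem \ref{thm:scal} needs the boundary condition.
\item For $p<1$, $W_p$ has zero boundary conditions by H\"older's inequality. So Theorem \ref{thm:scal} needs scaling, and it fails for $d=1$, where $\theta=2/3$.
\item $W_2\in H^s_{\rm loc}$ for every $s<-d/2$, so the exponent in Theorem \ref{thm:free} is optimal.
\end{itemize}
The field $\gff^\B+x_1$ shows that $\ell$ cannot be omitted from Theorem \ref{thm:scal}. Theorem \ref{thm:free} does not contain the result of \cite{AW}, where independence is not assumed.

\subsection{Outline}

The earlier proofs begin by identifying a covariance. We work instead with finite differences of the logarithm of the characteristic functional, in the spirit of the classical proof of the Darmois--Skitovich theorem \cite{KLR}. Section \ref{sec:first} turns the Markov property into a functional equation, which makes third differences local. In Section \ref{sec:est} we bound these differences by a sum over small balls, and show that scaling forces the tails of $\Delta h$ to be no heavier than those of $\Delta W_\theta$, once a condition on polynomial test functions is known. This condition is derived from the boundary condition in Section \ref{sec:scal}, and from conformal invariance in Section \ref{sec:conf}, where the non-Gaussian part is also identified. Section \ref{sec:free} proves Theorem \ref{thm:free} and depends only on Section \ref{sec:first}.

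Three further classical devices appear: a gliding hump as in Peetre's theorem \cite{Peetre}, the proof of Hyers' stability theorem by invariant means \cite{Hyers,Sz}, and Meisters' Diophantine argument for invariant linear forms \cite{Meisters}. Standard facts about distributions can be found in \cite{Hor}.

\section{First consequences of the Markov property}\label{sec:first}

Write $\Phi(f)=\E e^{i(h,f)}$. This is continuous on finite-dimensional subspaces of $\cD(U)$. For a function $F$ on a vector space, set $\delta_uF(f)=F(f+u)-F(f)$.

Let $\mathsf g$ be the fundamental solution of $\Delta$. If $g$ is smooth and $\zeta\in\cD(U)$ equals $1$ near a compact set $K$, then
\begin{equation}\label{eq:inv}
w=\zeta\cdot(\mathsf g*(\zeta g))\in\cD(U)\quad\text{satisfies}\quad\Delta w=g\text{ near }K.
\end{equation}
If $B\Subset U$ is a ball and $f\in\cD(B)$, there are $u_j\in\cD(U)$ with
\begin{equation}\label{eq:sweep}
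-\Delta u_j=f-f_j,\qquad\|f_j\|_1\le\|f\|_1,\qquad u_j\to G^Bf\text{ in }H^1,
\end{equation}
where the supports of the $f_j$ are disjoint from each other and from $\overline B$. To obtain $f_j$, sweep $f$ onto a slightly larger concentric sphere and convolve the resulting measure with a sufficiently narrow radial mollifier. Then take $u_j=\mathsf g*(f_j-f)$.

\begin{lemma}\label{lem:exch}
Suppose that $h$ has a Markov decomposition in a ball $B$. If $u\in\cD(B)$, $f,g\in\cD(U)$ and $g$ vanishes near $\overline B$, then
\[
\Phi(f+\Delta u+g)\,\Phi(f)=\Phi(f+\Delta u)\,\Phi(f+g).
\]
\end{lemma}

\begin{proof}
Both sides equal $\Phi_k(f+\Delta u)\Phi_k(f)\Phi_\ph(f+g)\Phi_\ph(f)$, where $\Phi_k$ and $\Phi_\ph$ are the characteristic functionals of the two summands.
\end{proof}

\begin{lemma}\label{lem:gauss}
Suppose that $(h,\Delta u)$ is Gaussian with variance $\sigma^2\|\nabla u\|_2^2$ for every $u\in\cD(U)$. Let $h=k+\ph$ be a Markov decomposition in a ball $B$. Then $k$ is a Gaussian field and
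\begin{equation}\label{eq:cov}
\Cov\big((k,f),(k,\Delta u)\big)=-\sigma^2(u,f),\qquad f\in\cD(U),\ u\in\cD(B).
\end{equation}
The restriction of $k-\E k$ to $\cD(B)$ has the law of $\sigma\gff^B$ and is a function of $\Delta h$.
\end{lemma}

\begin{proof}
Choose $w\in\cD(U)$ with $\Delta w=f$ near $\overline B$. Then $(h,\Delta w)=(k,f)+(\ph,\Delta w)$. By Cram\'er's theorem, independent summands of a Gaussian variable are Gaussian. So $(k,f)$ is Gaussian with variance at most $\sigma^2\|\nabla w\|_2^2$. Since $(k,\Delta u)=(h,\Delta u)$ is independent of $\ph$, the covariance in \eqref{eq:cov} is $\sigma^2\int\nabla w\cdot\nabla u=-\sigma^2(u,f)$.

For $f\in\cD(B)$, taking $w=-u_j$ from \eqref{eq:sweep} gives $\Var(k,f)\le\sigma^2\|\nabla G^Bf\|_2^2$. With \eqref{eq:cov}, this yields
\[
\Var\big((k,f)+(h,\Delta u)\big)\le\sigma^2\|\nabla(G^Bf-u)\|_2^2,\qquad u\in\cD(B).
\]
Now let $u\to G^Bf$ in $H_0^1(B)$.
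\end{proof}

\section{Estimates on the Laplacian of the field}\label{sec:est}

In this section $d\ge2$, so that $1\le\theta<2$, and $h$ is Markov with scaling. No boundary condition is assumed. Constants $c,C$ may depend on $d$ and on the law of $h$.

\subsection{A priori bounds}

Put $u_{x,r}=r^{1-d/2}u((\cdot-x)/r)$, so that $\Delta(u_{x,r})=(\Delta u)^{x,r}$. If $u\in\cD(\B)$ and $B(x,r)\Subset\B$, then $(h,\Delta u_{x,r})=(k,\Delta u_{x,r})$ has the law of $(h,\Delta u)$. Hence, for $u\in\cD(\R^d)$, the quantity $\Theta(u)=\Phi(\Delta u_{0,r})$ does not depend on $r$ once $r$ is small. It is the characteristic functional of a field $(X_u)$ on $\R^d$ which extends $\Delta h$ in law, and $\Theta(u_{x,r})=\Theta(u)$ for all $x$ and $r$. By Lemma \ref{lem:exch}, for any ball $B$ and any $w_0\in\cD(\R^d)$,
\begin{equation}\label{eq:exch}
\Theta(w_0+u+w)\Theta(w_0)=\Theta(w_0+u)\Theta(w_0+w)\quad\text{if }u\in\cD(B),\ \Delta w=0\text{ near }\overline B.
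\end{equation}
Let $\sm(u)=1-|\Theta(u)|^2=\Var e^{iX_u}$. If $X'$ is an independent copy of $X$, then $2\sm(u)=\E|e^{iX_u}-e^{iX'_u}|^2$. Thus $\sqrt\sm$ is subadditive.

\begin{lemma}\label{lem:apriori}
There are $K_0\ge2$ and $\alpha>0$ such that $\sm(u)\le C\|u\|_{C^{K_0}}^\alpha$ for all $u\in\cD(B(0,4))$.
\end{lemma}

\begin{proof}
We first claim that, for some $K_0$ and $c$, the bound $\|u\|_{C^{K_0}}\le c$ implies $|\Theta(u)|\ge1/2$. Suppose not. Fix balls $B(x_n,4r_n)$ with disjoint closures, converging to a point outside all these closures. Choose $u_n\in\cD(B(0,4))$ with $|\Theta(u_n)|<1/2$ and $\|(u_n)_{x_n,r_n}\|_{C^n}\le2^{-n}$. Then $w=\sum_n(u_n)_{x_n,r_n}$ is a test function, and \eqref{eq:exch} with $w_0=0$ gives $|\Theta(tw)|\le\prod_n|\Theta(tu_n)|$. The left side is positive at $t=1/j$ for some integer $j$. Hence $\sm(u_n)\le j^2\sm(u_n/j)\to0$, a contradiction.

Now place at least $c\eps^{-d}$ separated copies $u_{x_i,\eps}$ of $u$ in $B(0,4)$. Their sum has $C^{K_0}$ norm at most $\eps^{1-d/2-K_0}\|u\|_{C^{K_0}}$. If this is small enough for the claim to apply, then $|\Theta(u)|^{c\eps^{-d}}\ge1/2$, so $\sm(u)\le C\eps^d$. Optimising in $\eps$ proves the lemma.
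\end{proof}

From now on $\|g\|=\|g\|_{C^{K_0}(B(0,4))}$. For $R\in\{1,2,3\}$, formula \eqref{eq:inv} gives a linear map $J_R$ from smooth functions to $\cD(B(0,R+1))$ with $\Delta J_Rg=g$ near $\overline{B(0,R)}$ and $\|J_Rg\|\le C\|g\|$.

Fix $\chi\in\cD(\B)$ whose translates by $d^{-1}\Z^d$ sum to one. Given $u\in\cD(\R^d)$ and $\eps\le1$, let $x_1,x_2,\dots$ be the points of $\eps d^{-1}\Z^d$ within distance $\eps$ of $\supp u$. For smooth $g$, set
\[
\chi_i=\chi((\cdot-x_i)/\eps),\qquad\hat g_i=\eps^\gamma g(x_i+\eps\,\cdot),\qquad u^{(i)}=\big(J_1\widehat{\Delta u}_i\big)_{x_i,\eps}.
\]
Then $\sum\chi_i=1$ near $\supp u$, and $\Delta u^{(i)}=\Delta u$ near $\overline{B(x_i,\eps)}$.

\begin{lemma}
$\Theta$ does not vanish.
\end{lemma}

\begin{proof}
Fix $u$. By Lemma \ref{lem:apriori} we can choose $\eps$ so that $\sm(tu^{(i)})\le1/4$ for all $i$ and all $t\in[0,1]$. Go from $0$ to $u$ in $n$ rounds, adding in each round the functions $\chi_iu/n$ one at a time. Just before $\chi_iu/n$ is added, the current point is $tu+w/n$ with $t\in[0,1]$ and $w=\sum_{l<i}\chi_lu$.

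Apply \eqref{eq:exch} with base point $tu^{(i)}+w/n$ and increments $\chi_iu/n$ and $t(u-u^{(i)})$. The right side is $\Theta(tu^{(i)}+(w+\chi_iu)/n)$ times the value of $\Theta$ at the current point. The first factor is nonzero for large $n$, uniformly in $t$ and $i$, by subadditivity of $\sqrt\sm$. The left side contains the value of $\Theta$ at the next point, so we conclude by induction.
\end{proof}

Let $L=\log\Theta$ be the branch with $L(0)=0$ which is continuous on finite-dimensional subspaces. Note that $L(-u)=\overline{L(u)}$. By \eqref{eq:exch}, continuity and a partition of unity for $u$,
\begin{equation}\label{eq:local}
\delta_u\delta_wL\equiv0\quad\text{whenever }\Delta w=0\text{ near }\supp u.
\end{equation}

\subsection{Second differences}

For $u\in\cD(\R^d)$ and $g,f\in C^\infty(\R^d)$, define
\[
S(u,g;f)=\delta_u\delta_wL(w_0),\qquad\text{where }\Delta w=g\text{ and }\Delta w_0=f\text{ near }\supp u.
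\]
By \eqref{eq:local}, the choice of $w,w_0\in\cD(\R^d)$ does not matter. So $S$ depends on $g$ and $f$ only near $\supp u$. We have $S(u_{x,r},g^{x,r};f^{x,r})=S(u,g;f)$ and
\begin{equation}\label{eq:add}
\begin{aligned}
S(u,g+g';f)&=S(u,g;f)+S(u,g';f+g),\\
S(u+u',g;f)&=S(u,g;f)+S(u',g;f+\Delta u).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:loc}
For $u\in\cD(\R^d)$, smooth $g,f,f'$ and $\eps\le1$,
\[
|S(u,g;f+f')-S(u,g;f)|\le2\sum_i\ \sup_{\|\tilde f\|\le CM\eps^\gamma}\big|S(J_1\widehat{\Delta u}_i,\hat g_i;\tilde f)\big|,
\]
where $M$ bounds the $C^{K_0}$ norms of $f$ and $f'$ within distance $5$ of $\supp u$.
\end{lemma}

\begin{proof}
We first show that the left side vanishes if $\supp f'\cap\supp\Delta u=\emptyset$. It equals $|\delta_u\delta_{w'}\delta_wL(w_0)|$, where $\Delta w'=f'$ near $\supp u$. The supports of $\Delta u$ and $\Delta w'$ are then disjoint. So $w$ is a sum of two test functions, each supported away from one of them, and \eqref{eq:local} applies to each.

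In general, change $f$ into $f+f'$ by adding the $\chi_if'$ one at a time. In the $i$th step we may replace $u$ by $u^{(i)}$, by \eqref{eq:add} and the previous paragraph applied to $u-u^{(i)}$. Rescaling $B(x_i,\eps)$ to $\B$ gives the bound.
\end{proof}

We next measure how strongly $h$ depends on $\Delta h$ in a given region. For $V$ bounded and open, let $\cF_V=\sigma(X_u:u\in\cD(V))$. For smooth $g$, choose $w\in\cD(\R^d)$ with $\Delta w=g$ near $\overline V$, and set
\[
P_V(g)=\E[e^{iX_w}\mid\cF_V]/\Theta(w),\qquad\sv_V(g)=\E|P_V(g)-1|^2,\qquad\sv=\sv_{B(0,3)}.
\]
The variable $P_V(g)$ is determined by the numbers $\E[P_V(g)e^{iX_u}]=\Theta(w+u)/\Theta(w)$, $u\in\cD(V)$. By \eqref{eq:local} it does not depend on $w$. The quantity $\sv_V(g)$ increases with $V$, is even in $g$, and is continuous along lines. Moreover $\sv_{B(x,3\eps)}(g)=\sv(\eps^\gamma g(x+\eps\,\cdot))$.

For disjoint $V_i$ the $\sigma$-fields $\cF_{V_i}$ are independent, by \eqref{eq:local}. Bessel's inequality for $e^{iX_w}-\Theta(w)$ therefore gives
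\begin{equation}\label{eq:bessel}
\sum_i\sv_{V_i}(\Delta w)\le\frac{\sm(w)}{1-\sm(w)}.
\end{equation}
Taking $w=J_3g$ shows that $\sv(g)\le C\|g\|^\alpha$ when $\|g\|$ is small. Taking $w=J_11$ and $c\eps^{-d}$ disjoint balls of radius $3\eps$ in $\B$ shows that $\sv(\eps^\gamma)\le C\eps^d$. Thus, identifying $s\in\R$ with a constant function,
\begin{equation}\label{eq:kappa}
\kappa:=\limsup_{s\to0}|s|^{-\theta}\sv(s)<\infty.
\end{equation}

\begin{lemma}\label{lem:basic}
If $u\in\cD(B(0,2))$ and $\|u\|,\|g\|,\|f\|\le c$, then $|S(u,g;f)|\le C\sqrt{\sm(u)\sv(g)}$.
\end{lemma}

\begin{proof}
Let $P=P_{B(0,3)}(g)$, $Y=e^{iX_{J_2f}}$ and $Y'=Ye^{iX_u}$. Both $Y$ and $Y'$ are $\cF_{B(0,3)}$-measurable, and $|\E Y|,|\E Y'|\ge1/2$ if $c$ is small. Since $\E P=1$,
\[
e^{S(u,g;f)}=\frac{1+\E[(P-1)Y'/\E Y']}{1+\E[(P-1)Y/\E Y]}.
\]
We have $\|Y'-\Theta(u)Y\|_{L^2}=\sqrt{\sm(u)}$, and hence $\|Y'/\E Y'-Y/\E Y\|_{L^2}\le C\sqrt{\sm(u)}$. By Cauchy--Schwarz, $|e^S-1|\le C\sqrt{\sm(u)\sv(g)}\le1/2$. The same holds with $tu$ in place of $u$ for $t\in[0,1]$, so $S$ is the principal logarithm of $e^S$.
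\end{proof}

\subsection{The sharp tail bound}

The rest of this section uses the following condition, which we verify later in both settings.
\begin{itemize}
\item[\textbf{(P)}] For each $K$ there is $C_K$ such that, for all small $s>0$, every real polynomial $p$ of degree at most $K$ with $\|p\|\le s$ is a sum of at most $C_K$ polynomials $q$ satisfying $\|q\|\le C_Ks$ and $\sv(q)\le C_Ks^\theta$.
\end{itemize}
Fix an integer $K\ge6d/\alpha$, and let $\mathcal P$ be the space of real polynomials of degree at most $K$. By (P), \eqref{eq:add} and Lemma \ref{lem:basic}, for small $s$,
\begin{equation}\label{eq:poly}
|S(u,p;f)|\le C\sqrt{\sm(u)}\,s^{\theta/2}\qquad(p\in\mathcal P,\ \|p\|\le s),
\end{equation}
whenever $u\in\cD(B(0,2))$ and $\|u\|,\|f\|$ are small.

For smooth $g$, write $\hat g_i=p_i+r_i$, where $p_i\in\mathcal P$ is the Taylor polynomial of $\hat g_i$ at $0$. If $M$ bounds sufficiently many derivatives of $g$, then
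\begin{equation}\label{eq:taylor}
\|p_i\|\le CM\eps^\gamma,\qquad\|p_i-p_i(0)\|\le CM\eps^{\gamma+1},\qquad\|r_i\|\le CM\eps^K.
\end{equation}
For bounded $M$ and small $\eps$, it follows that $\sqrt{\sm(J_1r_i)}$ and $\sqrt{\sv(r_i)}$ are $O(\eps^{3d})$.

\begin{prop}\label{prop:tail}
Assume (P). Then $A(s):=\sup\{\sm(J_1p):p\in\mathcal P,\ \|p\|\le s\}\le Cs^\theta$.
\end{prop}

\begin{proof}
Let $a(t)=1+\sup_{t\le s\le1}s^{-\theta}A(s)$. This is nonincreasing, and $a(t)\le2t^{-\theta}$. Let $\Lambda=-\operatorname{Re}L$, so that $\sm\le2\Lambda$.

Fix a small $t_0$, and take $p\in\mathcal P$ with $\|p\|\le t\le t_0$. Put $u=J_1p$, so that each derivative of $u$ is $O(t)$. We have
\[
S(u,\Delta u;0)-S(u,\Delta u;-\Delta u)=L(2u)-3L(u)-L(-u),
\]
and the real part of the right side is $4\Lambda(u)-\Lambda(2u)$. Apply Lemma \ref{lem:loc} with $\eps=t^{1/(2\gamma)}$, and put $s=t\eps^\gamma=t^{3/2}$. Then $\eps^d=t^{\theta/2}$ and $\eps^{3d}=s^\theta$. By \eqref{eq:add}, Lemma \ref{lem:basic}, \eqref{eq:poly} and \eqref{eq:taylor},
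\[
|4\Lambda(u)-\Lambda(2u)|\le C\eps^{-d}\big(A(Cs)^{1/2}+\eps^{3d}\big)\big(s^{\theta/2}+\eps^{3d}\big)\le Ct^\theta a(t^{3/2})^{1/2}.
\]
Use this for $u,2u,4u,\dots$ until $2^nt\in(t_0/2,t_0]$, at which point $\Lambda(2^nu)\le1$. Since $\theta<2$,
\[
\Lambda(u)\le4^{-n}+C\sum_{j<n}4^{-j}(2^jt)^\theta a(t^{3/2})^{1/2}\le Ct^\theta a(t^{3/2})^{1/2}.
\]
Hence $a(t)\le Ca(t^{3/2})^{1/2}$ for all $t\le1$. Iterating gives
\[
a(t)\le C^2\big(2t^{-\theta(3/2)^n}\big)^{2^{-n}},
\]
and the right side tends to $C^2$ as $n\to\infty$.
\end{proof}

\subsection{Identifying the quadratic part}

\begin{prop}\label{prop:quad}
Assume (P). There is $\sigma\ge0$ such that the functional
\[
N(\Delta u)=L(u)+\tfrac12\sigma^2\|\nabla u\|_2^2
\]
on $\mathcal E=\Delta\cD(\R^d)$ satisfies, for all $g,g',f\in\mathcal E$,
\[
|\delta_g\delta_{g'}N(f)|\le C\sqrt\kappa\int|gg'|^{\theta/2}.
\]
\end{prop}

\begin{proof}
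Fix $u,g,f,f'$ and let $\eps\to0$ in Lemma \ref{lem:loc}. Split each of $\widehat{\Delta u}_i$ and $\hat g_i$ into its value at $0$, the rest of its Taylor polynomial, and the remainder. Recall that $\gamma\theta=d$. Proposition \ref{prop:tail} and \eqref{eq:taylor} give
\[
\sqrt{\sm(J_1\widehat{\Delta u}_i)}\le\eps^{d/2}\big(C|\Delta u(x_i)|^{\theta/2}+o(1)\big).
\]
By \eqref{eq:add}, Lemma \ref{lem:basic}, \eqref{eq:kappa} and \eqref{eq:poly}, the $i$th term in Lemma \ref{lem:loc} is therefore at most
\[
\eps^d\big(C\sqrt\kappa\,|g(x_i)\Delta u(x_i)|^{\theta/2}+o(1)\big),
\]
uniformly in $i$. Here $C$ does not depend on $u,g,f,f'$. Summing over $i$, we find that $f\mapsto S(u,g;f)$ has oscillation at most $C\sqrt\kappa\int|g\Delta u|^{\theta/2}$.

Every abelian group carries a translation invariant mean on its bounded functions. Let $b(u,g)$ be the mean of $f\mapsto S(u,g;f)$ over the additive group $C^\infty(\R^d)$. By \eqref{eq:add}, $b$ is additive in each variable, and
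\begin{equation}\label{eq:hyers}
|S(u,g;f)-b(u,g)|\le C\sqrt\kappa\int|g\Delta u|^{\theta/2}.
\end{equation}
Since $\theta<2$, this implies $b(u,g)=\lim_nn^{-2}S(nu,ng;0)$. Consequently $b(u_{x,r},g^{x,r})=b(u,g)$, and $b(u,g)=0$ when the supports are disjoint. Also $b(u,g)=b(-u,-g)=\overline{b(u,g)}$.

By \eqref{eq:hyers} and Lemma \ref{lem:basic}, $b$ is bounded on $\{u\in\cD(B(0,2)),\ \|u\|,\|g\|\le c\}$. It is therefore bilinear and continuous. By the kernel theorem, locality and translation invariance, $b(u,g)$ is a finite sum $\sum c_\beta(\partial^\beta u,g)$. Scale invariance leaves only the term $\beta=0$. Its coefficient is nonnegative, because $S(u,-\Delta u;0)=-2\operatorname{Re}L(u)\ge0$. Thus $b(u,g)=\sigma^2(u,g)$. Finally,
\[
\delta_{\Delta u}\delta_gN(f)=S(u,g;f)-\sigma^2(u,g),
\]
so the proposition follows from \eqref{eq:hyers}.
\end{proof}

\section{Proof of Theorem \ref{thm:scal}}\label{sec:scal}

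\begin{lemma}\label{lem:bc}
If $h$ has zero boundary conditions, then $\kappa=0$ and (P) holds.
\end{lemma}

\begin{proof}
Let $\eta\in(0,1/2]$. There is $\varrho\in(0,1/2)$ such that $\sm(w)\le\eta$ whenever $w\in\cD(\B)$ and $\Delta w$ is radial, supported in $\{|x|>1-\varrho\}$ and of $L^1$ norm at most $1$. This follows from the boundary condition, because such a $\Delta w$ is a difference of two nonnegative radial test functions in the same annulus, each of integral at most $2$.

Let $\mathcal A=\{1-3\varrho/4<|x|<1-\varrho/4\}$, and let $\psi$ be smooth and radial with $|\psi|\le c/\varrho$. Cut $\psi$ off outside a neighbourhood of $\overline{\mathcal A}$, and cancel its integral radially in the remaining part of $\{1-\varrho<|x|<1\}$. By Newton's theorem the result is the Laplacian of some $w\in\cD(\B)$, and $\sm(w)\le\eta$ if $c=c(d)$ is small. So \eqref{eq:bessel} gives
\begin{equation}\label{eq:radial}
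\sum_i\sv_{V_i}(\psi)\le2\eta\qquad\text{for disjoint }V_i\subset\mathcal A.
\end{equation}
By translation invariance of $X$, the same is true about any centre.

\emph{Step 1: $\kappa=0$.} Take $\psi=c/\varrho$. For small $\eps$, the annulus $\mathcal A$ contains $c'\varrho\eps^{-d}$ disjoint balls of radius $3\eps$. With $s=c\eps^\gamma/\varrho$, we get
\[
\sv(s)\le C\eta\eps^d/\varrho\le C\eta\varrho^{\theta-1}s^\theta\le C\eta s^\theta,
\]
because $\theta\ge1$. As $C$ does not depend on $\eta$, it follows that $\kappa=0$.

\emph{Step 2: condition (P).} Fix $K$, take $\eta=1/2$, and allow constants to depend on $K$ and $\varrho$. Let $a$ range over $\lambda\{0,\dots,K\}^d$, with $\lambda>0$ so small that all the annuli $a+\mathcal A$ contain a common ball. Place $c\eps^{-d}$ disjoint balls $B(x_i,4\eps)$ in this ball.

For $0\le m\le K$, let $\phi_m$ be a smooth $20$-periodic function equal to $t^m$ on $[-9,9]$. Consider the functions
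\[
\psi(x)=\phi_m\big(|x-a|^2/\eps-j\big),\qquad j\in\{0,\dots,19\}.
\]
Each is radial about $a$, and their number and their suprema are bounded independently of $\eps$. So there is $c_1>0$ such that \eqref{eq:radial} applies to $t\psi$ whenever $|t|\le c_1$. Integrate over $t$ and sum over the family. We find a single index $i$ such that, for every $\psi$ in the family,
\begin{equation}\label{eq:good}
\int_{-c_1}^{c_1}\sv\big(t\eps^\gamma\psi(x_i+\eps\,\cdot)\big)\,dt\le C\eps^d.
\end{equation}
Define
\[
\pi_a(y)=\frac{|x_i+\eps y-a|^2-|x_i-a|^2}{\eps}=2(x_i-a)\cdot y+\eps|y|^2.
\]
Then $|\pi_a|\le8$ on $B(0,4)$. Write $|x_i-a|^2/\eps=n_a+\vartheta_a$ with $n_a\in\Z$ and $|\vartheta_a|\le1/2$. For $j\equiv n_a$ modulo $20$, the function $\psi(x_i+\eps\,\cdot)$ coincides on $B(0,4)$ with the polynomial $q_{a,m}=(\pi_a+\vartheta_a)^m$. These polynomials have bounded norms.

Each $\pi_a^m$ is a combination of $q_{a,0},\dots,q_{a,m}$ with bounded coefficients. Since $\pi_a=\pi_0-2a\cdot y$, the $m$-fold finite difference of $a\mapsto\pi_a^m$ at $a=0$, with steps $\lambda e_{j_1},\dots,\lambda e_{j_m}$, is exactly
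\[
m!\,(-2\lambda)^m\,y_{j_1}\cdots y_{j_m}.
\]
Hence a polynomial $p$ of degree at most $K$ with $\|p\|\le s$ is a combination of the $q_{a,m}$ with coefficients at most $C_2s$ in modulus, where $C_2$ does not depend on $\eps$.

Choose $\eps$ so that $c_1\eps^\gamma=2C_2s$. Each coefficient is then $t\eps^\gamma$ with $|t|\le c_1/2$. By \eqref{eq:good}, there is $t'\in[0,c_1/2]$ with
\[
\sv(t'\eps^\gamma q_{a,m})+\sv((t-t')\eps^\gamma q_{a,m})\le C\eps^d\le Cs^\theta.
\]
Splitting every term in this way proves (P).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scal}]
By Lemma \ref{lem:bc} and Proposition \ref{prop:quad}, $N$ is additive. It is continuous along lines and $N(-g)=\overline{N(g)}$, so it is linear and purely imaginary. Thus $X_u$ is Gaussian with variance $\sigma^2\|\nabla u\|_2^2$. Apply Lemma \ref{lem:gauss} in $\frac12\B$ and rescale to obtain $h=\sigma\gff^\B+\ell$ in law.

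If $h$ is continuous in probability, then $u\mapsto\E X_u$ is a distribution, and so is $\ell$. The former is translation invariant, hence constant, and it is zero by scaling. So $\ell$ is harmonic, and the boundary condition gives $\ell(0)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:conf}}\label{sec:conf}

The fields in the theorem satisfy Assumptions \ref{ass:conf}. Indeed, the GFF does, the map $f\mapsto|F'|^2f\circ F$ preserves $\int f$ and $\int|f|$, and $\tau\mathcal C+c_0$ splits into its restrictions to $D'$ and $D\setminus D'$.

For the converse, note that $h^\D$ is Markov with scaling. So Section \ref{sec:est} applies, with $d=\gamma=2$ and $\theta=1$. If $D$ is a bounded Jordan domain, then $\Delta h^D$ has the law of $(X_u)_{u\in\cD(D)}$, by the Markov property in a large disc containing $D$. Since $\Delta(u\circ F)=|F'|^2(\Delta u)\circ F$, conformal invariance gives $\Theta(u\circ F)=\Theta(u)$ for conformal maps $F$ between such domains.

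\subsection{The law of the Laplacian}

\begin{lemma}
Condition (P) holds.
\end{lemma}

\begin{proof}
Let $q$ be a holomorphic polynomial with $|q|\le1/2$ on $B(0,4)$. Define $F$ by $F'=1+q$ and $F(0)=0$. As $\operatorname{Re}F'>0$, the map $F$ is injective on $B(0,4)$, and it sends $B(0,3)$ into $B(0,6)$. For small $s$, conformal invariance and \eqref{eq:kappa} give
\[
\sv(s|1+q|^2)=\sv_{F(B(0,3))}(s)\le\sv_{B(0,6)}(s)=\sv(4s)\le C|s|.
\]
The span of the functions $|1+q|^2$ contains $1$ and $|q|^2=\frac12(|1+q|^2+|1-q|^2)-1$. By polarisation it contains all real polynomials. Those of degree at most $K$ lie in the span of finitely many of these functions, which proves (P).
\end{proof}

\begin{prop}\label{prop:stable}
There are $\tau\ge0$, $\beta\in\R$ and a real linear functional $\ell_0$ such that, with $\nu(s)=-\tau|s|+i\beta s\log|s|$,
\[
L(u)=-\tfrac12\sigma^2\|\nabla u\|_2^2+\int\nu(\Delta u)+i\ell_0(u).
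\]
\end{prop}

\begin{proof}
Let $R(g,g';f)=\delta_g\delta_{g'}N(f)$, with $N$ as in Proposition \ref{prop:quad}. Then $R$ is symmetric in $g$ and $g'$, is invariant under $f\mapsto f^{x,r}$ applied to all three arguments, and satisfies
\begin{equation}\label{eq:R}
|R(g,g';f)|\le C\int\sqrt{|gg'|},\qquad R(g,g'+g'';f)=R(g,g';f)+R(g,g'';f+g').
\end{equation}
The identity in \eqref{eq:R} implies
\[
R(g,g';f+f')-R(g,g';f)=R(g,f';f+g')-R(g,f';f).
\]
By Cauchy--Schwarz, $R$ is therefore uniformly continuous on $L^1$-bounded sets. A bounded function which annihilates $\mathcal E$ is harmonic, hence constant. So $\mathcal E$ is dense in the space of $L^1$ functions of integral zero, and $R$ extends to that space with all the properties above.

These properties show that $R(g,g';f)$ is unchanged when $g'$ or $f$ is altered on $\{g=0\}$, and likewise with $g$ and $g'$ exchanged. We can thus define $R$ for arbitrary bounded, compactly supported $g,g',f$, by cancelling their integrals on three disjoint distant sets. The result does not depend on how this is done, and the same properties persist.

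Let $r(a,b;c)=R(a1_Q,b1_Q;c1_Q)$ for a unit square $Q$. This is a continuous function on $\R^3$. For step functions on a grid of mesh $\eps$, \eqref{eq:R} and locality give
\[
R(g,g';f)=\sum_Qr\big(\eps^2g|_Q,\eps^2g'|_Q;\eps^2f|_Q\big).
\]
Subdividing the unit square shows that $r=n^2r(\cdot/n^2)$ for all integers $n\ge1$. By continuity, $r$ is positively homogeneous of degree one. Hence
\[
R(g,g';f)=\int r\big(g(x),g'(x);f(x)\big)\,dx
\]
for step functions, and by approximation for test functions.

By \eqref{eq:R}, $r(a,b;c)=r(a,b+c;0)-r(a,c;0)$. So the distribution $\partial_a\partial_br$ is annihilated by $\partial_b-\partial_c$, and by symmetry also by $\partial_a-\partial_c$. It is therefore $\mu(a+b+c)$ for a distribution $\mu$ on $\R$, homogeneous of degree $-1$. Any such $\mu$ is a combination of the Dirac mass and the principal value of $1/s$. Thus $\mu=\nu''$, with $\nu$ as in the statement and $\tau,\beta\in\C$. Since $r$ vanishes when $ab=0$, it follows that $r(a,b;c)=\delta_a\delta_b\nu(c)$. The relation $r(-a,-b;-c)=\overline{r(a,b;c)}$ shows that $\tau$ and $\beta$ are real.

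Now $N(g)-\int\nu(g)$ is additive on $\mathcal E$. As in the proof of Theorem \ref{thm:scal}, it is linear and purely imaginary. Finally $\tau\ge0$, because $\operatorname{Re}L(tu)\le0$ for small $t$.
\end{proof}

\subsection{Recovering the field from its Laplacian}

Adding an independent multiple of $\mathcal C$ to each $h^D$ preserves Assumptions \ref{ass:conf} and increases $\tau$. The added noise can be divided out of the characteristic functional at the end. So we may assume that $|\beta|\le2\tau/\pi$, which is the condition for $e^\nu$ to be the characteristic function of a $1$-stable law.

Let $Z$ be the white noise with $\E e^{i(Z,f)}=\exp\int\nu(f)$, defined for bounded, compactly supported $f$. Take $D=2\D$ and $h_0=\sigma\gff^D+Z$, with independent summands. By Proposition \ref{prop:stable}, $\Delta h^D$ has the law of $\Delta h_0+\ell_0$.

\begin{lemma}\label{lem:meas}
For open $V\subset D$ and $f\in\cD(D)$, the variable $(Z,f1_V)$ is a.s.\ a measurable function of $((h_0,\Delta u))_{u\in\cD(V)}$.
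\end{lemma}

\begin{proof}
By approximation in probability we may assume $f\in\cD(V)$. Suppose first that $f\in\cD(B)$ for a disc $B\Subset V$, and take $u_j\in\cD(V)$ as in \eqref{eq:sweep}. Then
\[
(h_0,-\Delta u_j)=(Z,f)-(Z,f_j)+\sigma(\gff^D,-\Delta u_j).
\]
The last term converges in $L^2$ to the Dirichlet pairing $\Xi=\sigma\langle\gff^D,G^Bf\rangle_\nabla$. The variables $(Z,f_j)$ are independent, and $|\E e^{-it(Z,f_j)}|\ge e^{-\tau|t|\|f\|_1}$. By the law of large numbers, for each $t$,
\[
\frac1n\sum_{j\le n}\frac{e^{it(h_0,-\Delta u_j)}}{\E e^{-it(Z,f_j)}}\longrightarrow e^{it((Z,f)+\Xi)}\quad\text{in }L^2.
\]
So $(Z,f)+\Xi$ has the required measurability.

For general $f\in\cD(V)$, apply this to the pieces $\chi_if$, supported in discs $B_i$ of radius $\eps$, and sum. These discs have bounded overlap. By Poincar\'e's inequality, the sum of the Gaussian terms has variance at most
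\[
C\sum_i\|\nabla G^{B_i}(\chi_if)\|_2^2\le C\eps^2\|f\|_2^2.
\]
Let $\eps\to0$.
\end{proof}

Using the same measurable functions, we construct $Z$ on the probability space of $h^D$. Then $\Delta(h^D-Z)$ is independent of $Z$, and it is Gaussian with variance $\sigma^2\|\nabla u\|_2^2$.

Let $h^D=k+\ph$ be the Markov decomposition in $\D$. The restriction of $\Delta h^D$ to $\D$ is that of $\Delta k$, and its restriction to $D\setminus\overline\D$ is that of $\Delta\ph$. By Lemma \ref{lem:meas}, $Z1_\D$ is a function of $k$, and $Z1_{D\setminus\overline\D}$ is a function of $\ph$. Hence
\[
h^D-Z=(k-Z1_\D)+(\ph-Z1_{D\setminus\overline\D})
\]
is a Markov decomposition in $\D$. By Lemma \ref{lem:gauss}, the restriction of $k-Z$ to $\D$ is $\sigma\gff^\D$ plus a deterministic linear functional $\ell$. It is a function of $\Delta(h^D-Z)$, so it is independent of $Z$. Since $k$ restricted to $\D$ has the law of $h^\D$,
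\begin{equation}\label{eq:almost}
\E e^{i(h^\D,f)}=\exp\Big(-\tfrac12\sigma^2(f,G^\D f)+\int\nu(f)+i\ell(f)\Big).
\end{equation}

\subsection{The deterministic part}

It remains to show that $\beta=0$ and that $\ell$ is a constant. Note that $\ell$ is not yet known to be continuous. Write $F^*f=|F'|^2f\circ F$.

\begin{lemma}\label{lem:mobius}
If a linear functional $\ell$ on $\cD(\D)$ satisfies $\ell(F^*f)=\ell(f)$ for all conformal automorphisms $F$ of $\D$, then $\ell(f)=c_0\int f$ for some $c_0$.
\end{lemma}

\begin{proof}
Let $f_n$ be the angular Fourier components of $f\in\cD(\D)$. They are supported in a fixed smaller disc, and each of their $C^j$ norms decays faster than any power of $|n|$. For $\omega=2\pi\sqrt2$ we have $|e^{in\omega}-1|\ge c/|n|$. So
\[
g=\sum_{n\ne0}\frac{in}{e^{in\omega}-1}f_n
\]
belongs to $\cD(\D)$. It satisfies $g(e^{i\omega}\cdot)-g=\dv(fY_0)$, where $Y_0(z)=iz$ generates the rotations. Thus $\ell(\dv(fY_0))=0$ for all $f$.

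By conjugation, the same holds for the generator $Y_a$ of the hyperbolic rotations about any $a\in\D$. The $Y_a$ span the tangent plane at each point. By a partition of unity, $\ell$ vanishes on the divergence of every smooth, compactly supported vector field. These divergences are exactly the test functions of integral zero.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:conf}]
Let $\rho(z)=2\log(1-|z|^2)$. For an automorphism $F$ of $\D$ we have $\log|F'|^2=\rho\circ F-\rho$, so $\int f\log|f|+(f,\rho)$ is invariant under $F^*$. By \eqref{eq:almost} and conformal invariance, $\ell(f)-\beta(f,\rho)$ is invariant too. Lemma \ref{lem:mobius} gives $\ell(f)=(f,\beta\rho+c_0)$.

Comparing \eqref{eq:almost} with Proposition \ref{prop:stable}, we get $\ell_0(u)=\beta(u,\Delta\rho)$ on $\cD(\D)$. But $\ell_0$ is translation invariant, whereas $\Delta\rho=-8(1-|z|^2)^{-2}$ is not constant. So $\beta=0$. This proves the theorem in $\D$, and conformal invariance transfers it to every domain.
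\end{proof}

\section{Proof of Theorem \ref{thm:free}}\label{sec:free}

Here $X_u=(h,\Delta u)$ for $u\in\cD(D)$. Regularity enters only through the following lemma.

\begin{lemma}\label{lem:osc}
Let $\zeta\in\cD(D)$, and let $w:\R\to\C$ be smooth and $2\pi$-periodic with mean zero. Then the average over $\{R\le|\xi|\le2R\}$ of $\E\big[1\wedge|(h,\zeta(x)w(\xi\cdot x))|^2\big]$ tends to $0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\hat w_j$ be the Fourier coefficients of $w$. The pairing equals $\sum_{j\ne0}\hat w_j\widehat{\zeta h}(-j\xi)$. The measure $|\xi|^{-d}d\xi$ is invariant under dilations, so Cauchy--Schwarz gives
\[
\int_{|\xi|\ge1}|(h,\zeta w(\xi\cdot x))|^2\frac{d\xi}{|\xi|^d}\le\Big(\sum_j|\hat w_j|\Big)^2\int_{|\xi|\ge1}|\widehat{\zeta h}(\xi)|^2\frac{d\xi}{|\xi|^d}.
\]
The right side is a.s.\ finite because $\zeta h\in H^{-d/2}$. The shell averages therefore tend to zero a.s., and bounded convergence finishes the proof.
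\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
\emph{Step 1: $X_u$ is Gaussian.} Let $g_1,g_2\in\cD(D)$ have disjoint supports. Where all four factors are nonzero, define
\[
R(f)=\frac{\Phi(f+g_1+g_2)\Phi(f)}{\Phi(f+g_1)\Phi(f+g_2)}.
\]
Write $u=\sum u_i$, with each $u_i$ supported in a ball $B_i\Subset D$ whose closure avoids $\supp g_1$ or $\supp g_2$. By Lemma \ref{lem:exch}, $R(\sum s_i\Delta u_i)$ is locally constant in each $s_i$ on the open set where it is defined. So $R(s\Delta u)$ is constant on any interval on which it is defined.

Let $w_1,w_2$ be smooth real $2\pi$-periodic functions with mean one and disjoint supports. By Lemma \ref{lem:osc}, there are $\xi_n$ such that $g_{j,n}=w_j(\xi_n\cdot x)\Delta u$ satisfies $(h,g_{j,n})\to X_u$ in probability, for $j=1,2$. Let $\phi$ be the characteristic function of $X_u$. Then
\[
\Phi(s\Delta u+t_1g_{1,n}+t_2g_{2,n})\to\phi(s+t_1+t_2)
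\]
locally uniformly. Apply the previous paragraph with $g_j=t_jg_{j,n}$ and let $n\to\infty$. We find that $\delta_{t_1}\delta_{t_2}\log\phi(s)$ does not depend on $s$, for small $s,t_1,t_2$. Thus $\log\phi$ is a polynomial of degree at most two near $0$, and $X_u$ is Gaussian.

\emph{Step 2: the covariance.} Since $h$ is a random distribution and $X$ is Gaussian, $u\mapsto X_u$ is continuous in $L^2$. Let $Q(u,w)=\Cov(X_u,X_w)$. By Lemma \ref{lem:exch} with $f=0$ and a partition of unity, $Q(u,w)=0$ if $\Delta w=0$ near $\supp u$. Using \eqref{eq:inv}, we can therefore write $Q(u,w)=b(u,\Delta w)$ on any ball $B\Subset D$. Here $b$ is a continuous bilinear form which vanishes on pairs with disjoint supports. By the kernel theorem, after shrinking $B$,
\[
b(u,g)=\sum_{|\beta|\le n}(a_\beta,g\,\partial^\beta u)
\]
for some distributions $a_\beta$.

Extend $X$ to complex test functions by linearity. For real $\zeta\in\cD(B)$, the function $p(\xi)=\Var X_{\zeta e^{i\xi\cdot x}}$ is a nonnegative polynomial. Its homogeneous part of degree $n+2$ is
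\[
-|\xi|^2\sum_{|\beta|=n}(a_\beta,\zeta^2)(i\xi)^\beta.
\]
We have $\Delta(\zeta e^{i\xi\cdot x})=(\Delta\zeta+2i\xi\cdot\nabla\zeta-|\xi|^2\zeta)e^{i\xi\cdot x}$. A Gaussian variable $Y$ satisfies $\E[1\wedge|Y|^2]\ge c(1\wedge\Var Y)$. So Lemma \ref{lem:osc} shows that the shell averages of $1\wedge(|\xi|^{-4}p(\xi))$ tend to zero. Hence $\deg p<4$, and $\deg p\le2$ because $p\ge0$. If $n\ge1$, it follows that $(a_\beta,\zeta^2)=0$ for $|\beta|=n$ and all $\zeta$. By polarisation these $a_\beta$ vanish. We may thus take $n=0$, so that $Q(u,w)=(a_0,u\Delta w)$.

Now use the symmetry of $Q$, with $w$ equal to $1$ or to $x_j$ near $\supp u$. This gives $\Delta a_0=0$ and $\Delta(x_ja_0)=0$, so $\partial_ja_0=0$. Since $D$ is connected, there is a single $\sigma\ge0$ with $Q(u,w)=\sigma^2\int\nabla u\cdot\nabla w$ on $\cD(D)$.

\emph{Step 3: the decomposition.} Let $u$ be supported in a ball $B\Subset D$. By Lemma \ref{lem:gauss} and the identity $\Phi(f+\Delta u)=\Phi_k(f+\Delta u)\Phi_\ph(f)$,
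\[
\Phi(f+\Delta u)=\Phi(f)\Phi(\Delta u)e^{\sigma^2(u,f)},\qquad f\in\cD(D).
\]
If this identity holds for $u$ and for $u'$, then it holds for $u+u'$. So it holds for all $u\in\cD(D)$.

The centred process $\bar X=X-\E X$ extends continuously to $H_0^1(D)$, and for $u$ in this space
\[
\E e^{i(h,f)+i\bar X_u}=\Phi(f)\exp\big(-\tfrac12\sigma^2\|\nabla u\|_2^2+\sigma^2(u,f)\big).
\]
Define $(h_1,f)=-\bar X_{G^Df}$. This field has the law of $\sigma\gff^D$, and we take a version which is a random distribution. Replacing $u$ by $u+G^Df$ in the last display gives
\[
\E e^{i(h-h_1,f)+i\bar X_u}=\Phi(f)e^{\frac12\sigma^2(f,G^Df)}\cdot e^{-\frac12\sigma^2\|\nabla u\|_2^2}.
\]
So $h-h_1$ is independent of $h_1$. Moreover $\Delta(h-h_1)=\E X$ is deterministic. The Laplacian maps the distributions on $D$ onto themselves, so we can choose $m$ with $\Delta m=\E X$. By Weyl's lemma, $H=h-h_1-m$ is a harmonic function.
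\end{proof}

\section{Open problems}

Without conformal invariance and without the boundary condition, further fields appear. For example, $\partial^\beta W_p$ is Markov with scaling when $p=d/(\gamma+|\beta|)$.

\begin{problem}
Classify all fields which are Markov with scaling. Is each of them the sum of a multiple of the GFF, an independent field with independent values on disjoint open sets, and a deterministic term?
\end{problem}

Our proofs use independence through Lemma \ref{lem:exch}, and they also use the locality of $\Delta$.

\begin{problem}
Can the fourth moment assumptions of \cite{AW} be removed or weakened, for the martingale-type characterisation of the GFF or for fractional Gaussian fields?
\end{problem}

\end{document}
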